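\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rr}{\mathsf R}
\newcommand{\Ss}{\mathsf S}

\begin{document}
\title{Queues and the Arratia--Steele conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arratia and Steele conjectured that the Chv\'atal--Sankoff constant of an alphabet with $k$ letters is $2/(1+\sqrt k)$. We disprove this for all sufficiently large $k$. The true constant is smaller by $(\kappa+o(1))k^{-3/2}$, where $\kappa>0$ is an explicit integral for Hammersley's process. The proof adds one row at a time to a queue, and expresses the failure of stationarity as a signed count of rectangles.
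\end{abstract}
\maketitle

\section{Introduction}

This paper is about the Chv\'atal--Sankoff constant $\gamma_k=\lim_n \E L(n,n)/n$, see \cite{CS}. Here $L(m,n)$ is the length of a longest common subsequence of independent uniform words $a\in[k]^m$ and $b\in[k]^n$. A common subsequence is an increasing chain of \emph{matches}, and we will meet such chains in three models:
\begin{enumerate}
\item The word model, where $(i,j)$ is a match if $a_i=b_j$.
\item The Bernoulli model, where each $(i,j)$ is a match independently with probability $1/k$.
\item Hammersley's model, where the matches form a Poisson process.
\end{enumerate}

The growth constant of the second model is $2/(1+\sqrt k)$, by a theorem of Sepp\"al\"ainen \cite{Se}. The Arratia--Steele conjecture says that $\gamma_k$ has the same value, see \cite[\S6.8]{P}. Simulations speak against it \cite{B1,Bu}, and Lueker \cite{Lu} disproved the case $k=2$ with the help of a computer. We know of no disproof for any other $k$. For large alphabets the best result we are aware of is the theorem of Kiwi, Loebl and Matou\v sek \cite{KLM} that $\gamma_k\sim2/\sqrt k$, which is consistent with the conjecture. Boutet de Monvel \cite{B2} found numerically that the discrepancy decays like $k^{-3/2}$. He identified rectangles as its source, but found that his perturbative method could not capture it.

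Our method resembles the \emph{process of the last row} of Aas and Linusson \cite{AL}. They compute correlations for the multiline queues of Ferrari and Martin \cite{FM} by appending one more random row, which leaves the distribution unchanged. We append a row that is almost of the required kind, namely the positions of a random letter in $b$, and measure the effect.

\subsection{Results and conjectures}

\begin{theorem}\label{T:main}
Let $\kappa$ be the constant defined in \eqref{E:kappa}. Then $3/40<\kappa\le1$ and
\[
\gamma_k=\frac{2}{1+\sqrt k}-\frac{\kappa+o(1)}{k^{3/2}}\qquad(k\to\infty).
\]
In particular, the Arratia--Steele conjecture fails for all large $k$.
\end{theorem}

It also follows that $\gamma_k-\gamma_{k+1}\sim k^{-3/2}$, so the sequence is eventually strictly decreasing. Our proof gives no explicit threshold. It therefore leaves open finitely many cases of the following statement, which the simulations support.

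\begin{conjecture}
For every $k\ge2$ we have $\gamma_k<2/(1+\sqrt k)$.
\end{conjecture}

Section~\ref{S:back} collects what we need about queues. In Section~\ref{S:formula} we bound $\kappa$ and reduce Theorem~\ref{T:main} to a statement about adding rows. In Section~\ref{S:words} the effect of one row is written as a signed count of rectangles. This count is evaluated for the Bernoulli model in Section~\ref{S:bern}, and the two models are compared in Section~\ref{S:couple}.

\section{Background and definitions}\label{S:back}

Throughout, $\beta=\sqrt k$ and $\rho=1/(1+\beta)$, so that $\beta=(1-\rho)/\rho$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(k^{-C})$ for every $C$. We write $X\prec Y$ if $|X|\le k^\eps Y$ w.h.p.\ for every $\eps>0$.

\subsection{Paths and rectangles}
Consider an array with rows $1,\dots,t$, numbered from the top, and columns indexed by an interval of integers. Some cells are matches. The lower right corner of the cell $(i,x)$ is called the \emph{point} $(i,x)$. On the top side we place \emph{sources}: independent Bernoulli($\rho$) variables $\xi_x$, independent of everything else. Let $f(0)=0$ and $f(x)-f(x-1)=\xi_x$. On the bottom side we place a \emph{profile}, meaning an integer function $g$ whose \emph{drops} $\delta_x=g(x-1)-g(x)$ lie in $\{0,1\}$.

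A \emph{path} goes from a point $(0,x)$ to a point $(t,y)$ by steps right, steps down, and diagonal steps across matches. Its \emph{weight} is $f(x)+g(y)$ plus the number of diagonal steps. Let $M$ be the largest weight. A path of weight at least $M-K$ is \emph{$K$-optimal}, and so are its points. Let $F(z)$ and $G(z)$ be the largest weights that can be collected before and after the point $z$. The \emph{slack} of $z$ is $M-F(z)-G(z)$.

A path \emph{skirts} a cell if it visits its upper left and lower right corners without taking the diagonal step. The cell is \emph{open} if an optimal path skirts it. These are exactly the cells where a new match would raise $M$. A \emph{rectangle} is a set of four cells $\{i,i'\}\times\{j,j'\}$ with $i<i'$ and $j<j'$. Its \emph{sign} is
\begin{itemize}
\item $+1$ if all four cells are open;
\item $-1$ if $(i,j')$ and $(i',j)$ are open, the other two cells are not, and some path of weight $M-1$ skirts both of the latter;
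\item $0$ otherwise.
\end{itemize}
The signs are determined by the $1$-optimal paths and their weights.

\subsection{A queue with two lines}
Suppose first that there are no rows. Then $M$ is the maximum of $H=f+g$. We always assume that $H\to-\infty$ at any infinite end of the interval. A \emph{record} is a site where $H$ exceeds all its earlier values. Let $\tau_q$ be the first site with $H\ge M-q$. A site $j$ is \emph{free} if $f(j-1)+g(j)=M$, or equivalently if $H(j)=M$ and $\xi_j=0$. Let $P$ be the number of free sites.

This is a multiline queue with the drops as its first line and the sources as its second. The sources that no bully path reaches are the records. The free sites are the sites after the last record where the queue is idle.

\begin{lemma}\label{L:queue}
Let $g$ be any profile.
\begin{enumerate}
\item[(a)] Let $\mathcal I$ be the event that $\tau_0$ is not the left endpoint. Then $\P(P>u)=\beta\,\P(P=u,\mathcal I)$ for $u\ge0$. Hence $\E\binom P{u+1}=\beta\,\E[\binom Pu;\mathcal I]\le\beta^{u+1}$, and $\P(P\ge u)=(1-\rho)^u$ if there is no left endpoint.
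\item[(b)] On $\mathbb Z$, every increasing function $\Phi\ge0$ satisfies
\[\E\Phi(\xi_{\tau_q+1},\xi_{\tau_q+2},\dots)\le(q+1)\,\E\Phi(\xi_1,\xi_2,\dots).\]
\item[(c)] The set $\{H\ge M-K\}$ has diameter more than $W\beta$ with probability at most $C(K+1)^2W^{-1/4}$, where $C$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put a source at a free site $j$. This divides the probability by $\beta$. Afterwards $\tau_0=j$, and the free sites are the old ones to the right of $j$. On $\mathcal I$ the operation is undone by removing the source at $\tau_0$. Apply it to the free site that has exactly $u$ others to its right.

(b) Let $D_x$ be the event that $H(y)\le H(x)+q$ for all $y>x$. It is decreasing, so by Harris' inequality the left side is at most
$\E\Phi\cdot\sum_x\P(x\text{ is a record})\P(D_x)$. This sum is $q+1$.

(c) We may assume that $W$ is large. Cut the interval into blocks of length $w=\lfloor W\beta/2\rfloor$. For a block $B$ with sites on both sides, let $X_B$ be the maximum of $H$ to the right of $B$ minus its maximum to the left. Let $E_B$ be the event that the latter maximum is first attained in the block just before $B$. Put $\varphi(s)=\sum_B\P(E_B,X_B=s)$. Considering the block after that of $\tau_K$, we see that the probability in question is at most $\sum_{|s|\le K}\varphi(s)$.

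On $E_B\cap\{X_B=s\}$, either $\tau_0\in B$ or $\tau_{\max(s,0)}$ lies in the block before $B$. Hence $\varphi\le2$ and $\sum_{s\le0}\varphi(s)\le2$.

The sources in $B$ enter $X_B$ as an independent summand and do not affect $E_B$. So $\varphi$ is the convolution of a positive measure $\mu$ with the Binomial$(w,\rho)$ mass function. Let $v\asymp\sqrt W$ be the standard deviation of the latter. The mass function is at least $c/v$ within $v$ of the mean, so $\mu$ gives mass $O(v)$ to any interval of length $v$. At distance $u$ from the mean its increments are $O(v^{-2}e^{-u/v})$. Thus $\varphi$ has increments $O(1/v)$. Averaging over $-\sqrt v\le s\le0$ gives $\varphi(0)=O(v^{-1/2})$, and (c) follows.
\end{proof}

A new row on top raises $M$, by one, exactly when it has a match at a free site. In both the word model and the Bernoulli model this has probability at most $\beta/k$. Part (a) holds for every source density $\rho'$. So the longest chain $L$ in a $p\times q$ box has mean at most $\rho'q+p/(k\rho')$. For $p\le q$ take $\rho'=\sqrt{p/kq}$. In both models we obtain
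\begin{equation}\label{E:mean}
\E L\le 2\sqrt{pq}/\beta,\qquad L-\E L\prec1+\sqrt{\E L}.
\end{equation}
The second estimate is Talagrand's inequality, used as in \cite{KLM}.

\subsection{The process of the last row}
We now take the Bernoulli model with columns $\mathbb Z$. A \emph{staircase} is a doubly infinite lattice path with steps right and up. The increase of $F$ along an edge, traversed rightwards or downwards, is called a \emph{jump}. The next lemma says in particular that a new row preserves the law of the jumps. It is known, see \cite{Se,BEGG}, and \cite{AD,CG} for Hammersley's model.

\begin{lemma}\label{L:burke}
Let the sources have density $\mu$, and let $k\mu\theta=(1-\mu)(1-\theta)$. The jumps along a staircase are independent Bernoulli variables, of mean $\mu$ on horizontal edges and $\theta$ on vertical edges. They are independent of the cells below and to the right of the staircase.
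\end{lemma}

The reason is that a cell sends the pair of incoming jumps $11$ to $00$, sends $00$ to $11$ with probability $1/k$, and otherwise changes nothing. This preserves the product measure. Note that $\theta=\rho$ when $\mu=\rho$. After a half turn, the lemma applies to $G$ when $g$ has independent Bernoulli($\mu$) drops.

Let $\Rr g$ be the profile $G(0,\cdot)$ obtained by putting one Bernoulli row above $g$. We need a second kind of row. For $1/2\le\lambda<1$ let $\sigma_x$ be independent Bernoulli($\lambda\rho$) variables with partial sums $\sigma(x)$, and put
\[
\Ss g(x)=\max_{y\ge x}\bigl(\sigma(y)-\sigma(x)+g(y)\bigr).
\]
Call $g$ \emph{admissible} if $\delta_x=0$ for all small $x$ and $\delta_x=1$ for all large $x$. The next lemma is a form of the interchangeability of queues \cite{W,FM2}.

\begin{lemma}\label{L:swap}
For admissible $g$, the profiles $\Rr\Ss g$ and $\Ss\Rr g$ have the same law.
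\end{lemma}

\begin{proof}
Read from right to left. Let $e_x$ indicate a match in column $x$. The difference $d=\Ss\Rr g-g$ starts at $0$ and is the Markov chain
\[d(x-1)=\max\bigl(0,\ e_x-\delta_x,\ d(x)+\sigma_x-\delta_x\bigr).\]
Now write $d'=\Rr\Ss g-g=u+\nu$, where $u=\Ss g-g$ and $\nu\in\{0,1\}$. Let $\mu=\lambda\rho$, with $\theta$ as above. We show by induction that $d'$ has the transitions of $d$, and that $\nu$ is Bernoulli($\theta$) given the history of $d'$ whenever $d'\ge1$.

If $d'(x)>\delta_x$, the drop of $\Ss g$ at $x$ is $\sigma_x$, and the invariance for one cell gives both claims. If $d'(x)=\delta_x=0$, the next value of $(u,\nu)$ is $(1,0)$ with probability $\mu$, is $(0,1)$ with probability $(1-\mu)/k=\mu\theta/(1-\theta)$, and is $(0,0)$ otherwise. If $d'(x)=\delta_x=1$, the first two probabilities are $(1-\theta)\mu$ and $\theta\mu$. If $d'(x)<\delta_x$, then $d'$ stays at $0$. Each case agrees with the claims.
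\end{proof}

Finally we recall Burke's theorem for Bernoulli queues \cite{KOR}. Let
\[f^*(y)=\max_{x\le y}\bigl(f(x)+\sigma(y)-\sigma(x)\bigr),\qquad Q=f^*-f.\]
Then $Q$ is stationary and geometric with ratio $\lambda(1-\rho)/(1-\lambda\rho)$. There is a walk $\sigma^*$ such that the increments of $(f^*,\sigma^*)$ are distributed as those of $(f,\sigma)$, and
\begin{equation}\label{E:dual}
Q(y)=\max_{z\ge y}\bigl(\sigma^*(z)-\sigma^*(y)-f^*(z)+f^*(y)\bigr).
\end{equation}
Since $\max(f+\Ss g)=\max(f^*+g)$, it follows that
\begin{equation}\label{E:gain}
\E\max(f+\Ss g)-\E\max(f+g)=\E Q(0)\le\lambda/(1-\lambda).
\end{equation}

\section{The asymptotic formula}\label{S:formula}

\subsection{The constant}
Put independent Poisson processes of intensity one inside $[0,s]\times[0,t]$ and on each of its four sides. The sides through $(0,0)$ are \emph{initial} and the others are \emph{final}. Let $M$ be the largest number of Poisson points on a weakly increasing curve from $(0,0)$ to $(s,t)$. Let $M_1$, $M_2$ and $M_{12}$ be the same maximum with the points on the initial sides, the final sides, and all sides deleted. Let $\mathcal B$ be the event that both curves along the boundary collect $M$ points. Define
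\[p^+=\P(\mathcal B,\ M_1=M_2=M),\qquad p^-=\P(\mathcal B,\ M_1=M_2=M_{12}=M-1),\]
\begin{equation}\label{E:kappa}
\kappa=\int_0^\infty\!\!\int_0^\infty\bigl(p^+(s,t)-p^-(s,t)\bigr)\,ds\,dt.
\end{equation}
These two events are the continuous versions of the signs $+1$ and $-1$. We write $\kappa_A$ for the same integral over $[0,A]^2$.

\begin{proposition}\label{P:kappa}
We have $1/5<\iint p^+\le1$ and $\iint p^-\le1/8$.
\end{proposition}

\begin{proof}
The first event occurs if there are no points at all. By Jensen's inequality,
\[\iint p^+\ge\iint e^{-2s-2t-st}\,ds\,dt=\int_0^\infty\frac{e^{-2s}}{2+s}\,ds>\frac15.\]

Let $G(z)$ be the best count from $z$ to $(s,t)$, ignoring the initial sides. By the Poisson version of Lemma~\ref{L:burke} \cite{CG}, the drops of $G$ on the initial sides are independent Poisson processes of intensity one. So the changes of the slack along these two sides are independent walks, with steps $\pm1$ at rate one each. On the event defining $p^+$, both slacks start and end at $0$. Such a walk, killed at $-1$, spends expected time $1$ at $0$. Hence $\iint p^+\le1$.

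On the event defining $p^-$, both slacks go from $1$ to $0$ without becoming negative. Let $\phi(s)$ and $\psi(t)$ be the conditional probabilities that the two walks do this, given $G$. Let $E_{s,t}=\{M_1=M_{12}\}$. Then
\[p^-\le\E[\phi(s)\psi(t);E_{s,t}]\le\tfrac12\E[\phi(s)^2+\psi(t)^2;E_{s,t}].\]
We claim that $\int_0^\infty\E[\phi(s)^2;E_{s,t}]\,dt\le\E\phi(s)^2$.

By stationarity we may use the function $G$ of $[0,s]\times[0,T]$ for all $t\le T$. Then $E_{s,t}$ says that some optimal curve for $G(0,0)$ reaches $(s,t)$ using only interior points. Curves from $(x,0)$ must meet this one, so each $G(x,0)$ has an optimal curve through $(s,t)$. Add a point at $(s,t)$. This raises every $G(x,0)$ by one and leaves $\phi(s)$ unchanged. Now all optimal curves for $G(0,0)$ use the new point, and one of them uses no earlier point of that side. At most one point of a configuration has this property, so the Mecke formula gives the claim.

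By symmetry, $\iint p^-\le\int\E\phi(s)^2ds$. Take two independent copies of the points on the initial side. The last integral is then the expected time spent at the origin by a walk from $(1,1)$, with steps $(1,1),(-1,0),(0,-1)$ at rate one each, killed on leaving $\mathbb N^2$. This equals $\sum_{u\ge1}K_u3^{-3u}$, where $K_u$ counts the Kreweras excursions of length $3u$. It is known \cite{BM} that
\[\sum_{u\ge0}K_uz^{3u}=\frac{Y}{2z}\Bigl(1-\frac{Y^3}4\Bigr),\qquad Y=z(2+Y^3).\]
At $z=1/3$ we have $Y=1$, so the series is $9/8$ and the integral is $1/8$.
\end{proof}

\subsection{From rows to the growth constant}
Put
\[n=k^4,\qquad N=2n,\qquad r=\lfloor k^{0.51}\rfloor.\]
From now on $M_m$ denotes the maximal weight in the word model with $m$ rows, columns $1,\dots,N$ and $g=0$.

\begin{proposition}\label{P:rows}
Uniformly for $k^2\le m\le n-2r$,
\[\E M_{m+2r}-\E M_{m+r}=r\bigl(\rho-(\kappa+o(1))k^{-3/2}\bigr).\]
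\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The bounds on $\kappa$ follow from Proposition~\ref{P:kappa}. We have $\E M_0=\rho N$, and each row adds between $0$ and $1/\beta$ to the mean. So Proposition~\ref{P:rows} gives
\[\E M_n=\rho(N+n)-(\kappa+o(1))k^{5/2}.\]
Let $e=2\rho-\gamma_k$. Alexander \cite{Al} proved that $\E L(n,n)\ge\gamma_kn-C\sqrt{n\log n}$ with $C$ independent of the alphabet. The paths starting at $N-n$ therefore give $\E M_n\ge\rho(N+n)-en-o(k^{5/2})$. Thus $e\ge(\kappa+o(1))k^{-3/2}$.

By Lemma~\ref{L:straight} below, w.h.p.\ the optimal paths start at $N-y$ with $y=(1+o(1))n$. Superadditivity and symmetry give $\E L(n,y)\le\gamma_k(n+y)/2$. Concentration of $f$ and $L$ now yields $\E M_n\le\rho(N+n)-(1+o(1))en+o(k^{5/2})$. This is the reverse bound on $e$.
\end{proof}

The rest of the paper proves Proposition~\ref{P:rows}.

\section{Adding a letter}\label{S:words}

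Let $\omega$ be the configuration defining $M_m$, where $k^2\le m\le n$. We may let all paths end at $(m,N)$. Put a row $0$ without matches on top. Its open cells are the free sites for the profile $G(0,\cdot)$. For a set $U$ of columns, let $\omega^U$ be $\omega$ with all matches in these columns erased. Define
\[X_m=\sum_{|U|=2}\ \sum_{i=1}^m\bigl(\text{sign of }\{0,i\}\times U\text{ in }\omega^U\bigr).\]

\begin{proposition}\label{P:letter}
Uniformly in $m$, we have $X_m\prec k^{3/2}$ and
\[\E M_{m+1}-\E M_m=\rho-k^{-3}\E X_m+O(k^{-2+o(1)}).\]
\end{proposition}

We first show that nearly optimal paths are straight and few. In the two lemmas, $m$ and $N$ may be increased by bounded amounts.

\begin{lemma}\label{L:straight}
Fix $K$ and $0<\eps<1/10$, and let $w=k^{1/2+\eps}$. W.h.p., every piece of a $K$-optimal path that crosses $p$ rows and $q$ columns, with $p+q\ge4w$, has $p/q=1+o(1)$ and uses at least $k^\eps$ matches.
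\end{lemma}

\begin{proof}
First take a box with sides $p,q\asymp w$. Let $Z$ be the number of letters that occur exactly once on each side. Then $\E Z=(1-O(w/k))pq/k$. The matches are pairwise independent, so $\E Z^2\le(pq/k)^2+pq/k$. The $Z$ letters form a uniform permutation, whose longest increasing subsequence has mean $2\sqrt Z-O(Z^{1/6})$ by \cite{BDJ}. Since $\E\sqrt Z\ge(\E Z)^{3/2}(\E Z^2)^{-1/2}$, we get $\E L\ge(1-O(k^{-2\eps/3}))2\sqrt{pq}/\beta$. By superadditivity this extends to all \emph{balanced} boxes, meaning those with $p,q\ge w$ and $1/2\le p/q\le2$.

Let $\eta=k^{-\eps/3}$. By \eqref{E:mean}, w.h.p.
\[-\eta(p+q)\le\beta L-2\sqrt{pq}\le\eta(p+q+w),\]
where the upper bound holds for all boxes and the lower bound for all balanced ones. Also $\beta(f(N)-f(N-y))=y+O(\eta(y+m))$ for all $y$, w.h.p. Compare a $K$-optimal path starting at $N-y$ with the best one starting at $N-m$. We get $(\sqrt y-\sqrt m)^2=O(\eta(y+m))$, so the whole path has slope $1+O(\sqrt\eta)$.

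Each piece of the path is within $K$ of the longest chain in its box. Suppose that a piece spans a balanced $p\times q$ box. Take a subpiece spanning $\alpha p\times\alpha'q$, with $\alpha p+\alpha'q\ge(p+q)/3$. Apply the lower bound to the piece and the upper bound to its three parts. By concavity,
\[\tfrac12(\sqrt\alpha-\sqrt{\alpha'})^2\le1-\sqrt{\alpha\alpha'}-\sqrt{(1-\alpha)(1-\alpha')}=O(\eta).\]
So the slope changes by a factor $1+O(\sqrt\eta)$. Every piece in the statement is reached in $O(\log k)$ such steps. The count of matches follows from the lower bound.
\end{proof}

Tile the array by squares of side $\lceil\beta\rceil$. A \emph{strip} is a row or a column of squares. The next proof is a local modification argument, in the spirit of Kesten's pattern theorem.

\begin{lemma}\label{L:few}
For fixed $K$, the number $Z_K$ of squares in a strip that contain a $K$-optimal point satisfies $Z_K\prec1$, uniformly over strips.
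\end{lemma}

\begin{proof}
We show by induction on $u$ that $\E Z_K^u\le k^{o(1)}$ for all $K$. Let $D=K+40$, take $\eps$ and $w$ as above, and let $v=\lfloor k^{1/2-2\eps}\rfloor$. We may assume the conclusion of Lemma~\ref{L:straight} for $K+D$. We may also assume the following, which hold w.h.p.
\begin{enumerate}
\item No letter occurs $k^\eps$ times in a factor of $a$ or $b$ of length $w\log k$, and no box of that side contains $k^{3\eps}$ matches.
\item Every chain of at least $k^\eps$ matches in a box of side $5w$ has two consecutive matches that differ by more than $v$ in both coordinates.
\end{enumerate}
The first follows from binomial tail bounds. The expected number of shortest chains violating the second is at most $mN\cdot O(wv/k)^{k^\eps-1}$.

Consider a square counted by $Z_K$ and a $K$-optimal path through it. Within distance $O(w)$ of the square there is a $v\times v$ grid of points between two consecutive matches of this path. Insert $D$ new rows at distinct rows of the grid, and $D$ new columns without sources at distinct columns. Give both the letters $c_1,\dots,c_D$, in this order. We require that no factor of $a$ or $b$ of length $w\log k$ contains $c_l$ for $20$ indices $l$. This excludes a fraction $O(N(w\log k/k)^{20})=o(1)$ of the choices. So there are $\asymp v^{2D}k^D$ choices. Each gives a configuration $\omega'$ of size $(m+D)\times(N+D)$ with $\P(\omega')\asymp k^{-2D}\P(\omega)$. Its maximum satisfies $M-K+D\le M'\le M+2D$.

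Fix an optimal path of $\omega'$. Contracting the new rows and columns turns it into a $(K+D)$-optimal path of $\omega$, so it is straight in the sense of Lemma~\ref{L:straight}. It has at least $40$ matches in new rows or columns. By straightness and the choice of letters, fewer than $20$ lie in a new column and an old row, and fewer than $20$ in a new row and an old column. Hence the path visits the grid.

The part of this path within $O(w)$ of the strip has diameter $O(w)$. So $\omega'$ determines a box of side $O(w)$ that contains the $D$ inserted diagonal matches and the original square. This box has $O(k^{3\eps})$ matches. Therefore each $\omega'$ arises in $O(k^{3\eps D+\eps})$ ways.

Finally, $K$-optimal paths of $\omega$ lift to $(K+2D)$-optimal paths of $\omega'$. So $Z_K(\omega)=O(Z'(\omega'))$, where $Z'$ is the sum of $Z_{K+2D}$ over the strip and the next one. Summing over all choices gives
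\[\E Z_K^u\le1+O(k^{(7D+1)\eps})\,\E (Z')^{u-1}.\]
Since $\eps$ is arbitrary, this completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:letter}]
Put a random letter in front of $a$. It raises $M$ if and only if it is the letter of a free site. Let $P_u$ be the number of $u$-sets of free sites with a common letter. By the Bonferroni inequalities,
\begin{equation}\label{E:bonf}
k(\E M_{m+1}-\E M_m)=\E(P-P_2+P_3)+O(\E P_4).
\end{equation}
By Lemmas~\ref{L:queue}(a) and \ref{L:straight}, $\E\binom Pu=\beta^u$ up to a negligible error.

Let $|U|=u\le4$ and condition on everything except the letters in $U$. Let $\chi(c_1,\dots,c_u)$ indicate that all sites of $U$ are free when they get these letters. We also allow a blank $*$, which matches nothing. Then $\chi$ vanishes identically unless every site of $U$ is $4$-optimal in $\omega^U$. Such sites are $8$-optimal in $\omega$. By Lemma~\ref{L:few}, the number of such $U$ is $\prec\beta^u$.

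Let $I$ be the set of rows $i$ for which some point $(i,j)$ with $j\in U$ is $4$-optimal in $\omega^U$. However $U$ is filled, optimal paths use its matches only in rows of $I$. So a letter that does not occur in $I$ acts as a blank. By Lemma~\ref{L:few}, $I$ is covered by $\prec1$ intervals of length $\lceil\beta\rceil$. In any two given intervals of this length, the number of repetitions is dominated by a binomial variable of bounded mean. Hence $|I|\prec\beta$, and only $\prec1$ rows of $I$ share their letter with another row of $I$.

For $u=4$ we get $\E P_4\le k^{-1+o(1)}$. For $u=3$, the averages of $\chi(c,c,c)$ and of $\chi(c_1,c_2,c_3)$ are both $\chi(*,*,*)+O(|I|/k)$. Thus
\[\E P_3=\beta^3/k^2+O(k^{-1+o(1)}).\]
For $U=\{j<j'\}$ put $\Delta(c,c')=\chi(c,c')-\chi(c,*)-\chi(*,c')+\chi(*,*)$. Then
\[\E P_2-\frac1k\E\binom P2=\sum_U\E\Bigl[k^{-2}\sum_c\Delta(c,c)-k^{-3}\sum_{c,c'}\Delta(c,c')\Bigr].\]
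The last sum has at most $|I|^2\prec k$ nonzero terms.

Suppose that $c$ occurs in exactly one row $i$ of $I$. We claim that $\Delta(c,c)$ is the sign of $\{0,i\}\times U$ in $\omega^U$. Filling $U$ does not change $G(0,j')$. So both numbers vanish unless $j'$ is free in $\omega^U$. In that case $j'$ stays free exactly when $M$ is unchanged. Let $x$ and $x'$ indicate that $(i,j)$ and $(i,j')$ are open. Let $y$ and $y'$ indicate that $j$ is free before and after $(i,j')$ is made a match. No path uses two matches in row $i$, so
\[\Delta(c,c)=x\bigl(y-y'(1-x')\bigr).\]
If $x'=1$ this is $xy$. If $x'=0$ then $y'\ge y$, with strict inequality exactly when $y=0$ and a path of weight $M-1$ skirts $(0,j)$ and $(i,j')$. This proves the claim.

Rows outside $I$ give sign $0$. Hence $X_m\prec k^{3/2}$ and
\[\E P_2=\beta^2/k+k^{-2}\E X_m+O(k^{-1+o(1)}).\]
Insert these estimates in \eqref{E:bonf} and use $k\rho=\beta-\beta^2/k+\beta^3/k^2+O(1/k)$.
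\end{proof}

\section{Rectangles in the Bernoulli model}\label{S:bern}

Take the Bernoulli model with $t$ rows, columns $\mathbb Z$ and profile $g$. In this section we discard a rectangle of sign $-1$ if the upper left corner of its upper left cell has slack $0$. Let $Y_t$ be the sum of the signs of the remaining rectangles with top side in row $1$. Let $Y_t^A$ be the part with $i'-i\le A\beta$ and $j'-j\le A\beta$. Every contributing rectangle has an open cell in row $1$, so
\begin{equation}\label{E:dom}
|Y_t^A|\le A^2kP,\qquad\text{with }\E P^2=O(k).
\end{equation}

\begin{proposition}\label{P:bern}
The following hold uniformly over profiles with $\delta_x=0$ for $x\le0$ and $\delta_x=1$ for $x>N$.
\begin{enumerate}
\item[(a)] For fixed $A$ we have $k^{-3/2}\E Y_t^A\to\kappa_A$, uniformly for $r<t\le2r$.
\item[(b)] $\displaystyle\lim_{A\to\infty}\limsup_{k\to\infty}\frac1{rk^{3/2}}\sum_{t\le2r}\E|Y_t-Y_t^A|=0$.
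\end{enumerate}
\end{proposition}

Part (a) concerns local statistics along optimal paths. Martin, Sly and Zhang \cite{MSZ} proved the convergence of such statistics in exponential last passage percolation. We need uniformity in the profile, and argue differently. We insert a row $\Ss$ at the bottom, show that it is forgotten, and move it up with Lemma~\ref{L:swap}.

Fix $A$, let $t_0=\lfloor A\beta\rfloor+1$, and let $\Theta(g)=k^{-3/2}\E Y_{t_0}^A$. Then $k^{-3/2}\E Y_t^A=\E\Theta(\Rr^{t-t_0}g)$.

\subsection{The extra row is forgotten}

\begin{lemma}\label{L:forget}
For fixed $\lambda$ we have $\E\Theta(\Rr^tg)-\E\Theta(\Rr^t\Ss g)\to0$ as $k\to\infty$, uniformly over admissible $g$ and $t\ge r/2$.
\end{lemma}

\begin{proof}
Use $g$ and $\Ss g$ below the same array. Call a horizontal line \emph{$K$-merged} if the two slacks, truncated at $K+1$, agree on it. The slack of a higher point is the minimum, over the line, of the slack there plus a nonnegative term that does not involve the profile. So all lines above a $K$-merged line are $K$-merged. Above a $1$-merged line, all rectangles contribute equally in the two systems.

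Let $u_K(t)$ be the probability that the line at height $t$ is not $K$-merged, and let $s=\lceil\beta\rceil$. We show that for every $\eps>0$ there are $K$ and $c>0$ such that, for large $k$,
\begin{equation}\label{E:merge}
u_K(t)-u_K(t+s)\ge c\,(u_1(t)-\eps).
\end{equation}
Summing over multiples of $s$ gives $u_1(r/2)\to0$. The lemma then follows from \eqref{E:dom}.

Let $f$ be $F$ at height $t+s$, and let $g_1\le g_2$ be the two functions $G$ at height $t$. Put $H_l=f+g_l$. By Lemma~\ref{L:burke}, the pair $H_1,H_2$ fails to be $1$-merged with probability $u_1(t)$. Let $\Lambda=\{H_2\ge\max H_2-B-1\}$, and let $x_0$ be $\tau_{B+2}$ for $H_2$. Choose $B$ large, then $\eta$ small and $B'$ large. By \eqref{E:gain}, Lemma~\ref{L:queue} and Markov's inequality, the following hold with probability at least $1-\eps$.
\begin{enumerate}
\item $\max H_2-\max H_1\le B$. Hence $\Lambda$ contains all sites where $H_1$ or $H_2$ is within $1$ of its maximum.
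\item There is no source in $(x_0,x_0+\eta s]$, so $\Lambda$ lies to the right of this interval. Moreover $f\le f(x_0)+B'$ on $\Lambda$.
\item In the $s$ rows between the two lines, the matches outside the columns $(x_0,x_0+\eta s]$ raise each maximum by at most $B$.
\end{enumerate}
Let $K=2B+B'+1$ and $D=2(B+B'+K)+3$. Given all the above, with probability at least $c$ the matches in the remaining box form exactly one chain of length $D$. Suppose that they do. Then each maximum is raised by at least $D-B'$ and at most $D+B$.

At height $t$, the second slack is now at most $K$ on $\Lambda$. If $H_1,H_2$ are not $1$-merged, then $g_2-g_1$ is not constant on $\Lambda$. So this line is not $K$-merged.

On the other hand, in either system a $K$-optimal path misses at most $B+B'+K$ matches of the chain. It can therefore be rerouted through the middle match without loss. So the truncated slack at height $t+s$ is that of the problem of reaching the middle match, which is the same in both systems. This proves \eqref{E:merge}.
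\end{proof}

\subsection{The queue above the extra row}
In this subsection, limits are taken as $k\to\infty$ and $\lambda\to1$ jointly, and are uniform over admissible $g$. Let $g'=\Ss g$ and $H=f+g'$, and let $\tau_q$ refer to $H$.

\begin{lemma}\label{L:local}
Fix $q$ and $W$, and let $w=\lceil W\beta\rceil$. Up to $o(1)$ in total variation, the joint law of the sources and the drops of $g'$ in $(\tau_q,\tau_q+w]$, read from $\tau_q$, does not depend on $g$.
\end{lemma}

\begin{proof}
Let $\bar M(x)=\max_{y\le x}(f^*(y)+g(y))$. From the definition of $\Ss$, every record of $H$ is a record of $f-\sigma$. Conversely, a record $x$ of $f-\sigma$ is a record of $H$ if its \emph{margin} $H(x)-\bar M(x)$ is positive.

First we show that the margin of $\tau_q$ tends to infinity in probability. Suppose that it is at most $K$. Then $f^*+g$ comes within $K+q$ of its maximum weakly on both sides of $\tau_q$. Let $y_0$ be the first site where it does so. By Lemma~\ref{L:queue}(c) for $f^*$, we have $\tau_q\in[y_0,y_0+W'\beta]$ except with small probability, if $W'$ is large. Also $Q(\tau_q)=0$. By \eqref{E:dual}, the vanishing of $Q$ somewhere in this interval is an increasing event in the later steps of $f^*$. By Lemma~\ref{L:queue}(b) its probability is at most $(K+q+1)\P(\min_{[0,W'\beta]}Q=0)$. This tends to $0$ as $\lambda\to1$.

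Next, $\sigma(\tau_q+w)-\sigma(\tau_q)$ is tight. Indeed, suppose that the margin exceeds $u$, and delete $u$ steps of $\sigma$ in the window. The old site $\tau_q$ is then one of the last $q+u+1$ records. So the probability of having such a margin and at least $u$ steps is at most $(q+u+1)\binom wu\beta^{-u}$, which is small for large $u$.

Call $x$ \emph{deep} if it is a record of $f-\sigma$ and $f(x)+g'(x+w)>\bar M(x)$. We have $f(x)+g(x)\le\bar M(x)$ and
\[g'(x)\le\sigma(x+w)-\sigma(x)+\max\bigl(g(x),g'(x+w)\bigr).\]
By the previous two paragraphs, $\tau_q$ is thus deep with probability $1-o(1)$.

A deep site is a record of $H$ and has $g'(x+w)>g(x)$. So the drops of $g'$ in $(x,x+w]$ are the $\sigma_y$. Let $Q^+(y)=\max_{z\ge y}H(z)-H(y)$. Across the window,
\[Q^+(y-1)=\max\bigl(0,\ Q^+(y)+\xi_y-\sigma_y\bigr),\]
and $x=\tau_q$ exactly when $Q^+(x)=q$. Neither depth nor $Q^+(x+w)$ depends on the pattern $\pi$ of $(\xi,\sigma)$ in the window. Put $\alpha(q')=\sum_x\P(x\text{ is deep},\,Q^+(x+w)=q')$. Then
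\[\P(\tau_q\text{ is deep and is followed by }\pi)=\P(\pi)\sum_{q':\ \pi\text{ takes }q'\text{ to }q}\alpha(q'),\]
where $\P(\pi)$ is the product measure.

It remains to show that $\alpha\to1$ pointwise. Let $T$ be the $w$-step transition matrix of the recursion above. Summing over $\pi$ shows that $(\alpha T)(q)$ is at most $1$ and tends to $1$, for every $q$. The diagonal of $T$ is bounded below, so $\alpha$ is bounded. Also $T\to e^{W\mathcal G}$ with uniformly summable tails, where $\mathcal G$ is the generator of the simple random walk on $\mathbb N$ with rate one on each edge. So every subsequential limit satisfies $\alpha e^{W\mathcal G}=1$. The matrix $\mathcal G$ is symmetric, kills constants and is bounded on $\ell^\infty$. Multiplying by $e^{-W\mathcal G}$ gives $\alpha=1$.
\end{proof}

\begin{lemma}\label{L:value}
We have $\E\Theta(\Ss g)\to\kappa_A$.
\end{lemma}

\begin{proof}
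We first show that the limiting behavior does not depend on $g$. Put $t_0$ Bernoulli rows above $g'$. They raise the maximum by $O(1)$ in mean. So the vertical path at $\tau_0$ is $B$-optimal with probability close to one, if $B$ is large. Apply Lemma~\ref{L:queue}(c) to the top line and to the bottom line. With probability close to one, all $1$-optimal paths stay within $W'\beta$ of $\tau_0$, if $W'$ is large. By Lemma~\ref{L:queue}(b), the probability that $\tau_0-\tau_q\le W'\beta$ is at most $(q+1)W'^q/q!$. Choose $q$ large and then $W$ large. By Lemma~\ref{L:queue}(c) again, with probability close to one all $1$-optimal paths lie in the window of Lemma~\ref{L:local}. Then $Y_{t_0}^A$ is determined by the pattern there and by independent matches. By that lemma and \eqref{E:dom}, it suffices to treat one profile.

Take $g(x)=-\max(x,0)$, so that $g'=-\sigma$ on $x\le0$. Compare this with the \emph{stationary system}, which has profile $-\sigma$ on all of $\mathbb Z$ and whose paths must start at $x\le0$. The two functions $G$ agree to the left of $-W\beta$, unless for some $x\le-W\beta$ and $y>0$ the columns $(x,y]$ contain a chain longer than $\sigma(y)-\sigma(x)$. By \eqref{E:mean} and Markov's inequality on dyadic scales, this has probability $O(W^{-1/2})$. In both systems the optimal starting points lie to the left of $-W\beta$ with probability $1-o(1)$. This is because they are at, or within $O(\beta)$ of, the maximizers on $x\le0$ of a walk distributed as $f-\sigma$. Hence the two values of $Y^A_{t_0}$ agree with probability $1-o(1)$. Both satisfy \eqref{E:dom}.

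In the stationary system, fix the box spanned by $\{1,i\}\times\{j,j'\}$. Let $\Delta^{\rm loc}$ be the contribution of this rectangle when $M$ is replaced by the maximum of $F+G$ on the box. If $\Delta^{\rm loc}\ne0$, that maximum is attained at the lower left and upper right corners. So the true contribution is $\Delta^{\rm loc}1_{\mathcal L}1_{\mathcal R_{j'}}$. Here $\mathcal L$ says that $F+G$ is no larger anywhere directly left of the lower left corner than at that corner. Likewise $\mathcal R_{j'}$ says that it is no larger on the top line between $j'$ and $0$ than at $j'$.

Apply Lemma~\ref{L:burke} to $F$ on the staircase formed by these two lines and the left and top sides of the box. Apply it to $G$ on the staircase that uses the bottom and right sides instead. It follows that the three factors are independent. The probability of $\mathcal L$ does not depend on the box, and $\E\Delta^{\rm loc}$ depends only on its shape. Counting the free sites on the top line with Lemma~\ref{L:queue}(a) gives
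\[(1-\rho)(1-\lambda\rho)\,\P(\mathcal L)\sum_{j'\le0}\P(\mathcal R_{j'})=\beta.\]
Hence $\E Y^A_{t_0}=(1+o(1))\beta\sum\E\Delta^{\rm loc}$, summed over shapes with sides at most $A\beta$.

Now scale by $\beta$. The matches, the jumps of $F$ on two sides and the drops of $G$ on the other two converge to the five Poisson processes of Section~\ref{S:formula}. With probability $1-o(1)$, both $F$ and $G$ are constant on each corner cell. So $\E\Delta^{\rm loc}\to p^+-p^-$, and bounded convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bern}(a)]
The operation $\Rr$ preserves admissibility. By Lemma~\ref{L:swap}, $\Rr^t\Ss g$ has the law of $\Ss\Rr^tg$. Apply Lemmas~\ref{L:forget} and \ref{L:value}, letting first $k\to\infty$ and then $\lambda\to1$.
\end{proof}

\subsection{Large rectangles}
Let $L_{x,y}$ be the length of the longest chain in columns $(x,y]$ and at most $2r$ given rows. By \eqref{E:mean}, in either model we have w.h.p.
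\begin{equation}\label{E:span}
f(y)-f(x)-L_{x,y}\ge\frac{y-x-20r}{2\beta}\qquad(-N\le x\le y\le2N).
\end{equation}
For the profiles of Proposition~\ref{P:bern}, a $10$-optimal path from $x$ to $y$ has at most $2r+10$ sources in $(x,0]$ and at most $2r+10$ sites without a source in $(N,y]$. So w.h.p.\ it stays in $[-N,2N]$, and the largest width $y-x$ has a polynomially bounded second moment. Comparing with vertical paths, \eqref{E:span} shows that w.h.p.\ every $10$-optimal path satisfies
\begin{equation}\label{E:near}
y-x\le21r,\qquad f(y)+g(y)\ge\max(f+g)-11k^{0.01}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:bern}(b)]
Use one array with $2r$ rows. By Lemma~\ref{L:burke}, the rectangles with top side in row $2r-t+1$ are distributed as those in $Y_t$. Call a rectangle \emph{large} if it contributes and has a side longer than $A\beta$. We must show that the expected number of large rectangles is a small multiple of $r\beta^3$.

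Call an edge from $z$ to $z'$, directed right or down, free if $F(z)+G(z')=M$. Let $P_i$ count the free edges along the top of row $i$, and $C_j$ those along the left of column $j$. The top and left edges of an open cell are free. We claim that for fixed $u\ge1$,
\begin{equation}\label{E:moments}
\sum_i\E P_i^u+\sum_j\E C_j^u=O(r\beta^u).
\end{equation}
For rows this is Lemma~\ref{L:queue}(a). For a column, use the staircase that runs along the bottom line, up the left of column $j$, and along the top line. Adding a jump at a free vertical edge makes its lower end the last maximizer of $F+G$ on the staircase. The free edges below it stay free. As in Lemma~\ref{L:queue}(a) we get $\E\binom{C_j}u\le\beta^u\P(E_j)$, where $E_j$ says that the last maximizer lies on the vertical part. On $E_j$, the optimal path with the rightmost end meets that vertical line. So $\sum_j\P(E_j)=O(r)$ by \eqref{E:near}, and \eqref{E:moments} follows.

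The \emph{arm} and \emph{leg} of a cell are the lines going right and down from its upper left corner. Together with part of the bottom line they form a staircase. An open cell is \emph{spread} if its arm or leg contains a point of slack $0$ at distance more than $A\beta$ from the corner. There are at most $\sum P_iC_j$ large rectangles of sign $+1$, where the sum is over spread cells $(i,j)$.

For a large rectangle of sign $-1$, the corner of the upper left cell has slack $1$. The first points of slack $0$ on its arm and leg are entered by jumps. Remove these two jumps, which multiplies the probability by $\beta^2$. The two edges become free, the free edges on the arm and leg stay free, and the cell becomes spread. So the expected number of large rectangles is at most
\[\E\sum_{(i,j)\text{ spread}}\bigl(P_iC_j+\beta^{-2}P_i^2C_j^2\bigr).\]
By \eqref{E:moments}, the sum of $(P_iC_j)^u$ over all open cells has mean $O(r\beta^{2u+1})$. By Cauchy--Schwarz, used twice, it suffices to show that the expected proportion of rows containing a spread cell is small.

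Call a row \emph{good} if the points of slack $0$ on its top line have diameter at most $W\beta$, and it has at least $\beta/W$ open cells in columns with $C_j\le W^2\beta$. The open cells of row $i$ are the free sites of $F(i-1,\cdot)+G(i,\cdot)$, unless one of these sites carries a match. By Lemma~\ref{L:queue}(a), there are at least $2\beta/W$ of them with probability $1-O(1/W)$. By \eqref{E:moments}, the columns with $C_j>W^2\beta$ contain $O(r\beta/W^2)$ open cells in mean. Together with Lemma~\ref{L:queue}(c), this shows that the expected proportion of bad rows is $O(W^{-1/4})$.

Let $A=20W^4$, and suppose that a good row contains a spread cell. The distant point then lies on the leg. An optimal path through it stays within $W\beta$ of the leg for $A\beta$ rows. The good rows among these have all their open cells in one set of at most $5W\beta$ columns. So there are at most $5W^4\beta$ of them, and at least half of the $A\beta$ rows are bad. By double counting, the number of rows with a spread cell is at most a constant times the number of bad rows. Now let $W\to\infty$.
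\end{proof}

\section{From words to independent matches}\label{S:couple}

\begin{proof}[Proof of Proposition~\ref{P:rows}]
Let $r<t\le2r$, and take the word model with $m+t-1$ rows and the empty row $0$. Call the rows $0,\dots,t-1$ \emph{upper}. Let $g$ be the profile given by the other $m$ rows, extended to $\mathbb Z$ as in Proposition~\ref{P:bern}. We compare the upper rows with $t$ Bernoulli rows above the same $g$, with the same sources. We claim that they can be coupled so that, for some $c>0$,
\begin{equation}\label{E:couple}
\P\bigl(|X_{m+t-1}-Y_t|>k^{1.3}\bigr)=O(k^{-c}).
\end{equation}

Let $\mathcal W$ be the set of columns within $V=k^{0.63}$ of the first maximizer of $f+g$. By Lemma~\ref{L:straight} it lies inside $[1,N]$ w.h.p. The bounds \eqref{E:near} hold in both models. Apply Lemma~\ref{L:queue}(c) with $W=k^{0.12}$. Except with probability $O(k^{-0.01})$, all $10$-optimal paths of both models stay in $\mathcal W$ during the upper rows.

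Condition on $b$, the lower rows and the sources. The number of columns in $\mathcal W$ whose letter is repeated in $\mathcal W$ is $\prec V^2/k$, since this holds for all windows at once. So the restriction to $\mathcal W$ of a row of the word model is within $\prec V^2/k^2$ of a Bernoulli row in total variation. A Bernoulli row is empty in $\mathcal W$ with probability $1-O(V/k)$. Since $rV^2/k^2\le k^{-0.23}$, we can make the two arrays agree in $\mathcal W$ except with probability $O(k^{-0.2})$. All rectangles in the upper rows then have the same sign in both models.

It remains to account for the differences between the definitions of $X$ and $Y$. Only columns $j,j'$ that are $8$-optimal starting points can contribute. By Lemma~\ref{L:queue}(c), these lie within $k^{0.505}$ of each other, except with probability $O(k^{-c})$. By Lemma~\ref{L:straight}, all $8$-optimal paths leave the upper rows to the right of them. So the lower rows contribute no rectangles to $X$. Moreover, erasing the columns $j,j'$ changes no sign unless one of them has a match in the upper rows. There are $\prec rV/k$ such columns in $\mathcal W$.

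Consider finally the rectangles discarded in Section~\ref{S:bern}. For these, $j-1$ maximizes $f+G$ on the top line and $G$ drops at $j$. Between two such sites there is a source, so there are $\prec V/\beta$ of them. Thus $\prec k^{0.14}$ columns are exceptional. Each belongs to $O(rV)=O(k^{1.14})$ relevant rectangles. This proves \eqref{E:couple}.

Now average over $t$. On the exceptional event of \eqref{E:couple}, $X$ contributes $o(k^{3/2})$ to the mean, because $X\prec k^{3/2}$. So does $Y$, by \eqref{E:dom} and Proposition~\ref{P:bern}(b). Since $\kappa_A\to\kappa$, Proposition~\ref{P:bern} gives
\[\frac1r\sum_{r<t\le2r}\E X_{m+t-1}=(\kappa+o(1))k^{3/2}.\]
Proposition~\ref{P:letter} completes the proof.
\end{proof}

\noindent
{\bf Open problem:} Does $\kappa$ have a closed form?

\end{document}
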